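# Partially-Predrawn Crossing Number in Single-Exponential Time

Claude

*Autonomous unpublished manuscript*

**Abstract.** The partially predrawn crossing number is the least number of new crossings needed to extend a given drawing of a subgraph to the whole graph $G$. Hamm and Hliněný showed that one can decide in time $f(k)\cdot n^3$ whether it is at most $k$. We give a deterministic algorithm that runs in time $2^{O(k)}\cdot n$ if $G$ is connected, whatever the predrawn part, and in time $2^{O(k\log k)}\cdot n$ on all inputs. In particular, the classical crossing number can be decided in time $2^{O(k)}\cdot n$, as conjectured by Grohe.

## 1 Introduction

Deciding whether a graph of size $n$ can be drawn in the plane with at most $k$ crossings is NP-hard [10]. Its parameterised complexity has been studied for a long time:

- Grohe [11] gave an $f(k)\cdot n^2$ algorithm and conjectured that time $2^{O(k)}\cdot n$ is achievable (see also [20]).
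- Kawarabayashi and Reed [15] outlined an $f(k)\cdot n$ algorithm.
- Colin de Verdière and Magnard [8] obtained time $2^{\mathrm{poly}(k)}\cdot n^2$, which was extended to many variants in [7].
- Lokshtanov, Panolan, Saurabh, Sharma, Xue and Zehavi [20] obtained the best bound so far, $2^{O(k\log k)}\cdot n$.

In the extension version, the input is a *partially drawn graph* $(G,\mathcal H)$, where $\mathcal H$ is a drawing of a subgraph $H$ of $G$. We look for a drawing of $G$ that extends $\mathcal H$ with at most $k$ new crossings. The case $k=0$ is solvable in linear time [1]. Hamm and Hliněný [12] introduced the general problem, Partially Predrawn Crossing Number, and solved it in time $f(k)\cdot n^3$. For connected $G$, Hamm, Klute and Parada [13] extended fixed-parameter tractability to drawings with forbidden crossing patterns. Both algorithms use Courcelle's theorem. The faster algorithms listed above do not treat predrawn subgraphs.

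#### Contributions

**Theorem 1.1.** *Partially Predrawn Crossing Number can be solved deterministically*

*(a) in time $2^{O(k)}\cdot n$ if $G$ is connected, or if $H$ is connected or empty;*

*(b) in time $2^{O(k\log k)}\cdot n$ on every input.*

**Corollary 1.2.** *Whether a graph has crossing number at most $k$ can be decided in time $2^{O(k)}\cdot n$.*

We do not obtain the bound of (a) for all inputs; Section 5 describes the remaining case. Like [11, 12], we work in two phases.

I. Given $O(k)$ edges whose removal makes $G$ planar, we cut the graph along curves that stay away from the crossings. This yields $O(k^3)$ instances, one of which has treewidth $O(k)$ and the same solution value.

II. We solve these instances by dynamic programming. A state describes how the two sides of a separation interleave in a drawing. There are only $2^{O(k)}$ shapes of states, but a shape can be labelled by the separator in $k^{\Theta(k)}$ ways. We choose separators that lie on trees of bounded degree. Such a tree is drawn with few crossings, and its unlabelled drawing determines the labelling up to $2^{O(k)}$ possibilities.

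The edges needed in Phase I are found by a recursion that calls both phases (Section 4).

Several ingredients come from earlier work. Phase I uses Baker's shifting [2] in the form of [16], and the near-rigidity of drawings of 3-connected graphs, also exploited in [6]. Our angles and chiralities play the roles of the framing cycles and flippability of [12]. Dynamic programming over partial drawings appears in [8, 20]. Our decomposition uses the uncrossing of well-linked sets as in Korhonen [18]; trees of low degree on well-linked sets go back to [5, 23]. Section 4 adapts ideas from sparsification [9] and protrusion replacement [4].

Statements marked with ∗ are proved in the Appendix.

## 2 Preliminaries

### 2.1 Partial graph drawings

Graphs may have parallel edges but no loops. We use the notions of drawing and extension from [12], and we draw on the oriented sphere. The *planarisation* of a drawing has a vertex at each crossing. A *corner* of a plane graph is a pair of consecutive edge ends at a vertex. The *radial graph* has one edge per corner, joining its vertex to its face. Distance in this graph is *radial distance*. For a plane graph $\mathcal H$, let $N(\mathcal H)$ be the incidence graph of its components and faces. It is a tree.

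The drawing $\mathcal H$ is given combinatorially, and $n$ counts vertices, edges and predrawn crossings. We planarise $\mathcal H$, attach a predrawn pendant edge to each of its isolated vertices, and delete all other isolated vertices. This preserves the solution value. We assume $k\ge1$.

### 2.2 Labelled instances

A *labelled instance* is a graph with the following data. Each edge is a *wall* or is *free*, and may be *uncrossable*. Each vertex has a prescribed cyclic order of its walls. Each side of a wall may carry a *label*. The faces of the subdrawing formed by the walls are *wall faces*. A drawing, on one or several spheres, is *valid* if

- no uncrossable edge is crossed and no two walls cross;
- the walls at each vertex have the prescribed clockwise order;
- all labelled sides on a common wall face have the same label.

We view $(G,\mathcal H)$ as a labelled instance. The walls are the edges of $H$, and each side is labelled by its face in $\mathcal H$.

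**∗Lemma 2.1.** *The solution value of $(G,\mathcal H)$ is the least number of crossings in a valid drawing. On a single sphere, the walls of a valid drawing form a drawing equivalent to $\mathcal H$.*

Consider the bipartite graph that joins each component of $G$ to the faces of $\mathcal H$ bordered by its walls. The instance is *tight* if this graph is connected and no face is a cut vertex of it. A face is *shared* if it has at least two neighbours.

**∗Lemma 2.2.** *(a) An instance can be split in linear time into tight instances whose values add up to its value. If $G$ is connected, or $H$ is connected or empty, their graphs are connected.*

*(b) Every valid drawing of a tight instance on one sphere has a connected planarisation.*

*(c) In a drawing with connected planarisation and at most $k$ crossings, at most $4k$ wall faces border walls from different components of the graph.*

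We may thus assume that the instance is tight and has at most $4k$ shared faces.

### 2.3 Known results

We use linear-time planarity testing and decomposition into triconnected components [14], and the following facts.

**(K1)** A plane graph has treewidth $O(d)$ if its radial diameter is at most $d$ or it has no $d\times d$ grid minor [25].

**(K2)** In time $2^{O(w)}n$ one can find a tree decomposition of width $2w+1$ or refute treewidth at most $w$ [17].

**(K3)** Take a connected planar graph, an integer $\delta$ and offsets $o_1,o_2,o_3\in\{1,\dots,\delta\}$. In round $i=1,2,3$, run a breadth-first search in every current component, and delete the edges between levels $\ell$ and $\ell+1$ for all $\ell\equiv o_i \pmod\delta$. Any two vertices of a resulting component have distance $O(\delta)$ in the original graph [16].

**(K4)** A connected bridgeless plane graph of treewidth $w$ has a branch decomposition in which each separation is realised by a simple closed curve that meets the graph only in $O(w)$ vertices [21, 26].

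**(K5)** From a weighted family of partitions of a $w$-element set, one can select at most $2^w$ members so that, for every further partition, the least weight of a member whose join with it is a single block is preserved. The time is $2^{O(w)}$ times the size of the family [3].

**(K6)** Up to homeomorphism there are $2^{O(m)}$ plane graphs with $m$ edges and no isolated vertices [27], and they can be listed in time $2^{O(m)}$.

## 3 Algorithm for partially predrawn crossing number

In this section we are given a set $F$ of $O(k)$ edges such that $P=G-F$ is planar. No embedding of $P$ needs to agree with $\mathcal H$.

### 3.1 Phase I – Treewidth

The new instances assign a *tag* to every labelled wall side. Sides with equal tags have equal labels. A valid drawing is *tame* if its planarisation is connected and the following hold.

**(T1)** Sides with the same tag lie on the same wall face.

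**(T2)** Different tags on one wall face come from different components of the graph, and their label is a shared face of $\mathcal H$.

**(T3)** Suppose the edges are split into two sets that meet in $w$ vertices. Then at most $2w$ wall faces border walls of both sets without bordering labelled sides of both.

**∗Theorem 3.1.** *In time $O(k^3n)$ we can construct $O(k^3)$ tagged instances $G'$ of size $O(n)$, connected if $G$ is, such that:*

*(a) every valid drawing of any $G'$ gives a valid drawing of $G$ with the same crossings;*

*(b) if $(G,\mathcal H)$ has value $q\le k$, then some $G'$ has treewidth $O(k)$ and a tame drawing with $q$ crossings.*

We now give the construction. By returning edges of $F$ to $P$, we may assume that $P$ and $G$ have the same components. Decompose each component of $P$ into blocks and triconnected components. Root this tree decomposition so that each block hangs from the highest node containing its cut vertex.

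Let $\tau$ be a 3-connected torso, with a plane embedding. The bridges of $V(\tau)$ in its component of $P$ are the *parts* of $\tau$. The attachments of a part form an edge or a vertex of $\tau$, called its *place*. A part whose place is a vertex is *pendant*. The *top* of $\tau$ is the set of vertices it shares with its parent, or an arbitrary vertex if $\tau$ is the root.

Fix a large constant $c$ and a sufficiently large $\delta=\Theta(k)$. We build one instance for each triple of offsets, and drop it if some step below cannot be carried out.

**Step 1: cells.** Apply (K3) to the radial graph of every $\tau$, and merge the resulting clusters that come within distance $2c$ of the top. The edges of $\tau$ between different clusters are *cut edges*. Deleting them leaves the *cells*. Each cell has radial diameter $O(k)$, measured in $\tau$.

The duals of the cut edges form a plane graph, whose components are called *networks*. Each face of a network is bounded by at least three cut edges, and their ends in that face lie in one cell.

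**Step 2: making cut edges real.** For each cut edge $e$ choose an end $v$. We require that $v$ is not incident with $F$. The *group* of an edge of $\tau$ at $v$ consists of the parts with that place. If $v$ has a wall in a non-pendant part, some pendant parts at $v$ also join groups:

- A pendant part with a wall at $v$ joins the group of the clockwise preceding non-pendant wall.
- Consider a pendant part with no wall at $v$ that contains a vertex $u\neq v$ of $H$. Let $f$ be the first face on the path in $N(\mathcal H)$ from the component of $v$ to that of $u$. The part joins the group of some wall at $v$ that borders $f$.

We require that the walls of each group are consecutive at $v$. Move the group of $e$ from $v$ to a new vertex $v_e$, and add an uncrossable edge $e^*=vv_e$. If $v$ had walls both inside and outside the group, then $e^*$ is a wall, obtained by splitting $v$ in $\mathcal H$. Otherwise it is free. Call the result $(G_1,\mathcal H_1)$. From now on $e^*$ represents the cut edge $e$.

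**Step 3: cutting.** Let $Q$ be a network, and cut each of its edges $e^*$ into two halves. For a face $\psi$ of $Q$ bounded by $e_1^*,\dots,e_p^*$ in this order, add a *collar*. It consists of two cycles $x_1\dots x_p$ and $y_1\dots y_p$ and the *rungs* $x_iy_i$. The half of $e_i^*$ in $\psi$ now ends at $x_i$. If $e_i^*$ is a wall, the rung continues it as a wall with the same labels.

Next take a 3-connected planar *backbone* of constant treewidth with disjoint triangular faces, one for each $\psi$. A prism with some vertices truncated will do. Join the triangle of $\psi$ to $x_1,x_2,y_2$ by a matching.

The collars, matchings and backbone form a 3-connected planar *gadget*, all of whose edges are uncrossable. We choose the matchings so that, in one of its two embeddings, every $x$-cycle bounds a face oriented like its $\psi$. This embedding has *chirality* $+$, and its mirror image has chirality $-$.

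**Step 4: labels.** If $Q$ has no wall, its gadget has none. Otherwise $Q$ is *blocking*, and we proceed as follows.

Given a chirality $\varepsilon$, each wall of $Q$ prescribes labels for its two incident faces of $\tau$. Each free edge of $Q$ requires its two faces to have equal labels. Call $\varepsilon$ *admissible* if these conditions are consistent. They then determine a labelling $\lambda_\varepsilon$ of the vertices of $Q$. We require that some chirality is admissible.

- The backbone triangles become walls without labels.
- If only one chirality is admissible, we force it by making a claw of the backbone, disjoint from the triangles, into unlabelled walls with a prescribed order.
- If no wall bounds $\psi$, then $\lambda_\varepsilon$ has one value $f_\varepsilon$ around $\psi$. If this value is the same for all admissible $\varepsilon$, make $y_1y_2$ a wall with this label on both sides. Otherwise make the $y$-cycle a cycle of walls, labelled so that in chirality $\varepsilon$ the side facing the $x$-cycle has label $f_\varepsilon$.

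A *zone* is a component of $G_1$ after cutting the edges of all blocking networks, together with its collars. From a wall rung $x_iy_i$ of a zone, follow the facial walk of $\mathcal H_1$ out of the zone until it first returns, say through the rung $x_jy_j$. The map $i\mapsto j$ is a permutation of the wall rungs of the zone.

For each cycle of this permutation, add a *closing vertex*. Join it to the corresponding vertices $y_i$ by uncrossable walls that continue the rungs, in the order of the cycle. We require that these $y_i$ lie in one collar.

Finally, the tag of a labelled side is the pair consisting of its label and its zone.

### 3.2 Phase II – Dynamic programming

Fix one instance $G'$. Its *elements* are its vertices, its tags and its *angles*, where an angle is a pair of consecutive walls at a vertex. Every edge *contains* its ends, and a wall also contains its angles and tags. Let $\mathcal I$ be the bipartite containment graph, whose edges we call *links*. A link is *soft* if it joins a vertex to a free edge or a tag to a wall.

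For an edge set $A$, let $\partial A$ be the set of elements contained both in an edge of $A$ and in an edge outside $A$.

**∗Lemma 3.2.** *For the instance in Theorem 3.1(b), the graph $\mathcal I$ has treewidth $O(k)$.*

We drop all instances for which (K2) refutes this bound. A *decomposition* is a rooted binary tree whose leaves are the edges of $G'$. We identify each node with the set of edges below it. For an inner node $t$ with children $A_1,A_2$, put $S_t=\partial A_1\cup\partial A_2$.

**∗Lemma 3.3.** *In time $2^{O(k)}n$ we can compute a decomposition with $|S_t|=O(k)$ for all $t$. If $G'$ is connected, we also obtain for every $t$ a tree $T_t\subseteq\mathcal I$ without angles such that:*

- *$T_t$ contains all vertices and tags of $S_t$, and its leaves lie in $S_t$;*
- *every node of $T_t$ has $O(1)$ soft links in $T_t$;*
- *$T_t$ meets each component of the wall graph in a connected set.*

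*Each tree is stored in size $O(k)$, by keeping only the first and last link of each path between elements of $S_t$ and branch nodes.*

#### Signatures

Take a valid drawing with connected planarisation, and colour the edges with two or three colours. A corner is *mixed* if its two edges differ in colour. The *trace* is the subgraph of the radial graph formed by the mixed corners.

The vertices of the trace are *terminals* (vertices or crossings of the drawing) and *centres* (faces of the drawing). Its faces are *regions*. Each region contains edges of exactly one colour.

The *signature* is the trace, up to orientation-preserving homeomorphism, together with:

1. the colour of each region;
2. the identity of each terminal vertex, and for each terminal crossing, which of its edges (if any) is a wall;
3. the partition of the trace edges into *classes* by the wall face containing them; for each class, the set of colours that have a labelled side on this face; and the label, if this set has at least two colours;
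4. the analogous data for the trace edges at each terminal vertex, where angles replace wall faces and serve as their own labels.

At an inner node $t$, the colours are $A_1$, $A_2$ and the rest. Merging two colours *projects* a signature $\rho$ to a two-coloured one. We write $\pi_1\rho$, $\pi_2\rho$ and $\pi\rho$ for the projections that single out $A_1$, $A_2$ and $A_1\cup A_2$.

An abstract signature at $t$ is *well formed* if the following hold. Its terminal vertices are exactly the vertices incident with several colours, and each touches regions of exactly those colours. Adjacent regions differ in colour. The edges at a centre lie in one class. Each crossing has degree four, two alternating colours and at most one wall.

**Lemma 3.4.** *Suppose each inner node $t$ has a list $\mathcal L_t$ of well-formed signatures of size $O(k)$. In time $\mathrm{poly}(k)\cdot(n+\sum_t|\mathcal L_t|)$ we can either report failure or find the number of crossings and the crossed edges of some valid drawing. If a valid drawing has all its signatures listed, we succeed with at most as many crossings.*

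*Proof.* Let $\sigma$ be a signature with colours $A$ and its complement. A *realisation* of $\sigma$ draws $A$ in the closure of the $A$-regions, without forbidden crossings. It meets the trace exactly in the terminals, puts each terminal vertex in its position, and passes a crossable edge of the recorded kind through each terminal crossing.

A realisation also has a locally constant labelling of the $A$-regions minus the walls. This labelling agrees with the labelled sides and takes one value along each class. The value is the recorded label if there is one. Otherwise it is some label if $A$ belongs to the colour set of the class, and a variable private to the class if not. The directions at each vertex are labelled by angles in the same way. A complete labelling by angles exists exactly when the walls have the prescribed order.

At a leaf, put $c(\sigma)=0$ if $\sigma$ has a realisation in which every $A$-region is a disc holding one segment of the edge, and $c(\sigma)=\infty$ otherwise. This is checked directly. At an inner node with children $t_1,t_2$, put
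$$c_t(\sigma)=\min\{\,c_{t_1}(\pi_1\rho)+c_{t_2}(\pi_2\rho)+x(\rho)\;:\;\rho\in\mathcal L_t,\ \pi\rho=\sigma\,\},$$
where $x(\rho)$ is the number of terminal crossings between $A_1$ and $A_2$. By induction, the value at the root is at most the number of crossings of any drawing whose signatures are listed.

Conversely, realisations of $\pi_1\rho$ and $\pi_2\rho$ can be placed in the regions of $\rho$ by homeomorphisms. Assign a value to each class of $\rho$ as follows:

- its recorded label, if there is one;
- the label used by the realisation of $A_i$, if its colour set is $\{A_i\}$;
- its variable in $\pi\rho$, otherwise.

Use an arbitrary label if the class does not occur in the relevant projection. In each child, a class either already has the assigned value or has a private variable, for which we substitute that value. Angles are treated alike. The result realises $\pi\rho$ and has $x(\rho)$ additional crossings.

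At the root we obtain a valid drawing. Backtracking gives its crossed edges. ∎

It remains to find short lists. We first bound the size of the traces.

**∗Lemma 3.5.** *If $G'$ has a tame drawing with $q\le k$ crossings, then it has one in which the trace at every node has $O(k)$ edges.*

**Lemma 3.6.** *For each $t$ we can list a family of well-formed signatures that includes the signature at $t$ of every tame drawing with at most $k$ crossings and a trace of size $O(k)$. This takes time $2^{O(k)}$ if $G'$ is connected, and time $k^{O(k)}$ otherwise.*

*Proof.* By (T2), every recorded label is a shared face or the label of a tag in $S_t$. All recorded vertices and angles lie in $S_t$. So (K6) and brute force give the bound $k^{O(k)}$.

Now let $G'$ be connected. Each tag lies on one wall face, and each wall face has at most one tag. We encode the signature in $O(k)$ bits, from which it can be decoded in polynomial time given $T=T_t$.

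*Drawing the tree.* Draw $T$ along the given drawing, with each edge node at a point of its edge. Put each tag inside its wall face and draw its links in that face. These links may cross the trace and the rest of $T$ many times, so we must simplify the picture.

The *special points* of $T$ are the elements of $S_t$, the branch nodes, and the crossings of the given drawing that lie on $T$. A wall component is *special* if it contains a special point or a crossing. The nodes of $T$ in special components that have a soft link are also declared special. Since $T$ has $O(k)$ leaves and meets each wall component in a subtree, there are $O(k)$ special points. They divide $T$ into $O(k)$ *arcs*.

A *strand* is a trace edge or an arc not contained in the walls. The interior of a strand avoids the special components. Every other wall component meets at most one strand, and does so in an interval.

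Let $\mathcal W$ be the wall subdrawing. The faces and components met by the interior of a strand form a subtree of $N(\mathcal W)$, and these subtrees are edge-disjoint. Hence the incidence graph of strands and wall faces is a forest. Moreover, a strand never returns to a face after passing to another one.

Call a wall face *busy* if it meets two strands or contains a special tag. Since the incidence graph is a forest, there are $O(k)$ incidences between strands and busy faces. Every face met by the trace is busy, because centres have degree at least two.

*Simplifying the picture.* In each busy face, delete the tag and shorten its $O(1)$ links to tiny stubs. Every remaining tag lies in a face met by only one strand. So distinct arcs and trace edges now meet only at special points and centres. Erase the loops of each arc. Then subdivide so that every edge meets at most one busy face. The result is a plane graph with $O(k)$ edges.

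Each busy face is a connected open set. We can therefore connect all edges that meet it by disjoint auxiliary curves inside it, internally disjoint from the picture. In total $O(k)$ curves suffice.

We record the resulting plane graph, with $O(1)$ marks per edge end. The marks give the role of each edge and point, the soft links, and the colours, colour sets and wall information of the signature. By (K6) this takes $O(k)$ bits.

*Decoding.* The record determines the trace and, through the auxiliary curves, its classes. Joining the stubs in a common face to a new node recovers an unlabelled copy of $T$, up to subdivision. We still have to identify this copy with $T$.

There are $O(k)$ choices for the image of a root. At a node of degree $d$, there are $O(1)$ ways to match the soft links. There are at most $d$ ways to match the other links, as the cyclic order of the walls at a vertex is prescribed. The degrees sum to $O(k)$, so there are $2^{O(k)}$ identifications.

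The identification names all terminal vertices and all tags of $S_t$, and hence gives every recorded label. Finally, at a terminal vertex the recorded angles are those in $S_t$, and they occur in a known cyclic order. One offset and $O(1)$ bits per trace edge determine them. ∎

Combining Lemmas 2.1 and 2.2, Theorem 3.1 and Lemmas 3.2–3.6 gives the following.

**Proposition 3.7.** *Given $O(k)$ edges whose removal makes $G$ planar, the problem can be solved within the time bounds of Theorem 1.1. For a yes-instance we also obtain the crossed edges of an optimal drawing.*

## 4 Finding a planarising edge set

A *rooted graph* $R$ has some distinguished vertices, its *roots*. Two graphs with the same roots are *equivalent* if, for every graph glued to them along the roots, the two results are both planar or both nonplanar. We call $R$ *reducible* if it has an equivalent topological minor with fewer edges and the same roots.

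**Lemma 4.1.** *An irreducible planar graph with $b$ roots has $O(b)$ edges.*

*Proof.* First fix $b$. There are finitely many equivalence classes, since planarity is definable in monadic second-order logic. By [24], each class has finitely many minimal members under rooted minors.

Take a minimal subgraph of $R$ that contains such a member, equivalent to $R$, as a rooted minor. This subgraph is equivalent to $R$, because planarity is minor-closed. It is also a subdivision of a graph of bounded size. So the maximum number $g(b)$ of edges of an irreducible planar graph with $b$ roots is finite.

Next suppose that $C$ is a cycle of $R$, and that a component of $R-V(C)$ has no root and contains a cycle. Let $e$ be an edge of the latter cycle. Recall that a graph is planar exactly when each bridge of $C$ together with $C$ is planar and the overlap graph of the bridges is bipartite [22]. Deleting $e$ affects neither condition, whatever is glued to the roots. So $R$ is reducible.

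A grid minor of order a large multiple of $\sqrt b$ produces this situation, since it has $b+1$ disjoint subgrids of constant order. By (K1), an irreducible $R$ has treewidth $O(\sqrt b)$.

A balanced separator now splits $R$ into two rooted graphs with $b_1,b_2\le 2b/3+O(\sqrt b)$ roots, where $b_1+b_2\le b+O(\sqrt b)$. Both are irreducible. The recurrence $g(b)\le g(b_1)+g(b_2)$ gives $g(b)=O(b)$. ∎

**Lemma 4.2.** *Let $G$ have $m\ge Ck$ edges, for a suitable constant $C$. In time $O(m)$ we can either conclude that $G$ has crossing number greater than $k$, or find $\Omega(m)$ edge-disjoint reducible subgraphs of constant size, each attached to the rest only at its roots.*

*Proof.* Pair up parallel edges greedily. If there are at least $m/20$ pairs, we are done.

Otherwise fix large constants $d$ and $r$. Consider every connected set $Z$ of at most $r$ vertices, each of degree at most $d$. Let $R_Z$ consist of the edges incident with $Z$, rooted at the neighbours of $Z$. A finite table tells us whether $R_Z$ is reducible. Choose a maximal edge-disjoint family of reducible $R_Z$. Each candidate overlaps $O(1)$ others, so it suffices to show that a large family exists whenever $G$ has a drawing with at most $k$ crossings.

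Let $Y$ contain the ends of the crossed edges and the vertices of degree greater than $d$. By the planar separator theorem [19], we can enlarge $Y$ so that each component of $G-Y$ has at most $r$ vertices. For suitable $C,d,r$, the ratio $|Y|/m$ is as small as we wish. At most $m/10+3|Y|+k$ edges lie within $Y$.

For each component $Z$ of $G-Y$, the graph $R_Z$ is drawn without crossings. Suppose it is irreducible. Then it has at least two roots. If it has exactly two roots $u,v$, then $R_Z+uv$ is nonplanar, so no other component has the same roots. By Euler's formula, the irreducible $R_Z$ therefore have $O(|Y|)$ roots in total. By Lemma 4.1 they have $O(|Y|)$ edges.

Thus at least $m/2$ edges lie in reducible graphs $R_Z$, each of which has at most $rd$ edges. ∎

*Proof of Theorem 1.1.* We show how to find, in time $2^{O(k)}m$, at most $2k$ edges whose removal makes $G$ planar, or conclude that $G$ has crossing number greater than $k$.

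If $m<Ck$, let $F_0=E(G)$. Otherwise reduce all subgraphs given by Lemma 4.2. The resulting topological minor has at most $(1-\epsilon)m$ edges for a constant $\epsilon>0$, and its crossing number is at most that of $G$. Recursively find a planarising set $F'$ for it.

Obtain $F_0$ from $F'$ by replacing each edge of a reduced subgraph by all edges of the original subgraph. Then $|F_0|=O(k)$. By equivalence, restoring the other subgraphs preserves planarity, so $G-F_0$ is planar.

Apply Proposition 3.7 to $G$ with empty predrawing and the set $F_0$. It either rejects or returns at most $2k$ crossed edges, as required. The running times form a geometric series.

Since $\mathcal H$ has been planarised, the crossing number of $G$ is at most the value of $(G,\mathcal H)$. One more application of Proposition 3.7 proves the theorem. ∎

## 5 Conclusion

We have shown that the crossing number can be decided in time $2^{O(k)}n$, and that the same bound holds for connected graphs with an arbitrary predrawn part. The hidden constants are large, and the finite table in Lemma 4.2 is not explicit.

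The factor $\log k$ remains only for tight instances with disconnected $G$. There the predrawing forces different components of $G$ to cross. A shared face may then occur in many zones, and the trees of Lemma 3.3 do not identify it. Can these instances also be solved in time $2^{O(k)}n$?

## A Additions to Section 2

*Proof of Lemma 2.1.* An extension of $\mathcal H$ is valid, possibly after mirroring.

Conversely, let $\mathcal W$ be the wall subdrawing on one sphere of a valid drawing. The labels define a homomorphism $N(\mathcal W)\to N(\mathcal H)$. It is injective on components, and on the faces around each component. A locally injective homomorphism between trees is injective.

The images for the different spheres are edge-disjoint subtrees that cover $N(\mathcal H)$. Take connected sums of the spheres in equally labelled faces, placing spheres without walls anywhere. This gives one sphere whose walls have the rotations and the tree of $\mathcal H$. Choosing the point at infinity in the outer face gives an extension. ∎

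*Proof of Lemma 2.2.* (a) Split the bipartite graph into its components and at all faces that are cut vertices. The wall components and faces of each resulting instance form a subtree of $N(\mathcal H)$, so its labels are the faces of its restricted predrawing. Values add up by restriction and by Lemma 2.1. If $H$ is connected or empty, at most one component of $G$ has walls, and all components are separated.

(b) Otherwise some closed curve avoids the drawing and has components of $G$ on both sides. These share at most the wall face containing the curve, contradicting tightness.

(c) Such a wall face contains a face of the planarisation that is incident with two components of the graph. That face has a crossing on its boundary. ∎

## B Additions to Section 3.1 – Proof of Theorem 3.1

For one triple of offsets, the construction takes linear time. Step 2 needs only offline ancestor queries in the decomposition tree and in $N(\mathcal H)$. The permutations in Step 4 are read off in one pass over the facial walks.

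**Part (a).** Put each component of the planarisation on its own sphere. We undo the networks one at a time.

The gadget of $Q$ is uncrossed and 3-connected, so it is embedded with some chirality $\varepsilon$. If $Q$ is blocking, $\varepsilon$ is admissible. The halves ending at $x_1,\dots,x_p$ are connected to each other through their cell, avoiding the gadget. They therefore lie in the only face containing all $x_i$, the one bounded by the $x$-cycle. The other faces of the gadget contain only its closing vertices and their edges.

If $Q$ is not blocking, the whole gadget lies in one wall face. If $Q$ is blocking, the wall rungs or the walls on the $y$-cycle force the labels along each $x$-cycle to be those given by $\lambda_\varepsilon$.

Discard the gadget and its closing vertices. Place the discs bounded by the $x$-cycles in the faces of $Q$, or of its mirror image, and rejoin the halves. Labels agree along $Q$, so the drawing stays valid. Finally, contract the uncrossed edges $e^*$.

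**Part (b).** Let $\mathcal D$ be an optimal drawing on one sphere. Its planarisation $\Gamma$ is connected by Lemma 2.2. *Mark* the $O(k)$ ends of crossed edges and of edges in $F$.

*Choosing the offsets.* Attach each marked vertex as a new leaf to the highest node that contains it. A child of a torso $\tau$ is marked if its subtree contains such a leaf.

If $\tau$ has exactly one marked child, and this child is not a new leaf, call its place *lone*. Otherwise call the places of all marked children *critical*. There are $O(k)$ critical places over all torsos. All other marked vertices in the component of $\tau$ lie in its top, or in parts whose place lies in its top.

In each round of (K3), the radial ball of radius $c$ around a critical place is split by only $O(1)$ offsets. We can therefore choose offsets that split none of these balls. All cut edges are then far from the top and from the critical places.

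*Rigidity.* Call a place *isolated* if no path in $\Gamma$, internally disjoint from $V(\tau)$, joins the interior of one of its parts to a part with another place or to a vertex of $\tau$ outside the place. A place is isolated if it and its parts have no marked vertex.

Draw each edge of $\tau$ along one of its parts. Facial cycles of $\tau$ are induced and non-separating [22]. So a facial cycle whose edges are isolated bounds a disc containing no other edge of $\tau$. Two such discs that share an edge are coherently oriented.

If the lone place is within distance $c$ of the top, it is far from all cut edges. Otherwise some cycle of $\tau$ separates it from the top and is incident only with faces whose places are unmarked. The discs along this cycle show that it also separates the two in $\mathcal D$. Hence the lone place is isolated.

It follows that all places near a cut edge are isolated. At an end $v$ of a cut edge, the non-pendant edges appear grouped by their places, in the order of $\tau$ or its reverse. At most one pendant part at $v$ is marked. So the pendant parts at $v$, with everything they cross, can be moved without changing the crossings. By optimality, a pendant part with no vertex of $H$ other than $v$ crosses no other component of $G$.

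If $v$ has no non-pendant wall, move all pendant parts together to a corner between two groups. Otherwise proceed as follows:

- Slide the parts with walls at $v$, in order, up to the preceding non-pendant wall.
- Move each part covered by the second rule of Step 2 next to its chosen wall. It stays in the same face $f$.
- Move the remaining parts to a corner between two groups.

These moves preserve validity and make every group consecutive. Splitting the vertices gives a valid drawing $\mathcal D_1$ of $G_1$.

Consider the disc of a face of $\tau$ incident with a cut edge. Its contents belong to isolated places on its boundary. So one face of the planarisation is incident with all edges $e^*$ on that boundary. Thus every network can be drawn in $\mathcal D_1$, as in $\tau$ or mirrored, crossing only its own edges $e^*$. The cut edges of any other network lie in one of its faces, so the networks can be drawn disjointly.

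*The drawing of $G'$.* Cut along each network. Place the contents of its faces in the $x$-cycles of its gadget, embedded with the corresponding chirality $\varepsilon$.

For a face $\psi$ of a blocking network, take the walls outside $\psi$. Contract each of their components that reaches $\psi$, and delete the others. This gives exactly the closing vertices of $\psi$ with their rotations. Draw them in the face bounded by the $y$-cycle. We obtain a valid drawing $\mathcal D'$ with the same crossings and a connected planarisation.

*Tameness.* Let $\Sigma$ be a component of the sphere minus the blocking networks. It contains at most one zone from each component of $G$, because the halves at each face of a network are connected through their cell.

In $\mathcal D'$, the set $\Sigma$ with its collars and $y$-faces carries walls obtained from $\mathcal H_1$ by contractions and deletions. These operations separate no face. The added triangles and single walls separate no labelled sides.

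An added $y$-cycle cuts off a new face with label $f_{-\varepsilon}\neq f_\varepsilon$. In $\mathcal D_1$, the face $f_{-\varepsilon}$ meets the network but not the boundary of $\psi$. It thus lies outside $\psi$, and its label occurs nowhere else in the zone. This proves (T1). The triangles separate different sets $\Sigma$, which gives (T2).

For (T3), note that each collar has a labelled side on the wall face containing its triangle. So a face counted in (T3) either lies within a backbone that has edges of both sets, or contains a triangle that, with its matching and collar, has edges of both sets. These subgraphs are connected, and each vertex lies in at most two of them.

*Treewidth.* Delete the $O(k)$ ends of $F$. What remains of $G'$ is a subgraph of a clique-sum of cycles, bonds, backbones and one graph $J$ per cell. Here $J$ consists of the cell, its subdivided cut edges, its collars and their triangles, and their closing vertices.

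All but at most $|F|$ closing vertices of $J$ represent a connected set of walls in $P$ outside the cell. Delete the exceptions. Each remaining closing vertex can be drawn in the embedding of $\tau$ by contracting edges outside the cell. Draw the collars close to the cell.

Contractions and deletions do not increase radial distances. A curve through a face of $\tau$ needs to cross only $O(1)$ collar edges. Every vertex of $J$ is within constant radial distance of the cell. So the resulting plane graph has radial diameter $O(k)$. By (K1), $J$ and hence $G'$ have treewidth $O(k)$. ∎

## C Additions to Section 3.2

*Proof of Lemma 3.2.* The planarisation of the tame drawing has treewidth $O(k)$. Add a free parallel copy of each of its edges and apply (K4).

Each resulting curve passes through $O(k)$ vertices, and hence through $O(k)$ angles and wall faces. By (T1), only $O(k)$ tags occur on both of its sides. Here (T2) and Lemma 2.2(c) bound the number of additional tags on these faces: there are at most $k+1$ components, and a wall face with tags from $j\ge2$ components contains at least $j-1$ corners at crossings.

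Represent each edge of $G'$ by one of its segments. The crossed edges contribute $O(k)$ further elements to each boundary. We obtain a decomposition with $|\partial A|=O(k)$ throughout. As each edge contains at most eight elements, the lemma follows. ∎

*Proof of Lemma 3.3.* By (K2) we obtain a decomposition with $|\partial A|=O(k)$ throughout. This suffices if $G'$ is disconnected, so assume it is connected.

The function $\mu(A)=|\partial A|$ is symmetric and submodular. Hence also
$$\mu(A\setminus B)+\mu(B\setminus A)\le\mu(A)+\mu(B).$$
Let $\mathcal P$ be the graph on the elements in which two are adjacent if some edge contains both. It is connected and has treewidth $O(k)$.

A *split* of $A$ is a bipartition $(B,C)$ with $\mu(B),\mu(C)<\mu(A)$. Call $A$ *robust* if it has no split.

**Claim.** If $A$ is robust, then $S=\partial A$ has size $O(k)$ and lies in a connected subgraph of $\mathcal P$ of bounded degree.

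Suppose $X$ separates disjoint sets $S_1,S_2\subseteq S$ in $\mathcal P$, where $|X|<|S_1|=|S_2|$. Let $B$ consist of the edges of $A$ that contain an element reachable from $S_1\setminus X$ in $\mathcal P-X$, and let $C=A\setminus B$. Then $\partial B\subseteq X\cup(S\setminus S_2)$ and $\partial C\subseteq X\cup(S\setminus S_1)$. This is a split, a contradiction. So by Menger's theorem, disjoint subsets of $S$ of equal size are joined by disjoint paths.

Let $s=|S|$; we may assume $s\ge6$. Call a connected set *big* if it contains more than half of $S$. If $\mathcal P-X$ has no big component, then $X$ separates two disjoint subsets of $S$ of size $\lfloor s/3\rfloor$. Hence $|X|\ge\lfloor s/3\rfloor$. Some bag of a tree decomposition is such a set, so $s=O(k)$.

Grow a path $L$ by repeatedly stepping into the big component of $\mathcal P-L$. This is possible because the new big component, if any, lies in the previous one and is adjacent to the vertex just added. In the end $L$ meets every big set.

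A separator between $S$ and $L$ thus leaves no big component. So there are $\lfloor s/3\rfloor$ disjoint paths from $S$ to $L$. Three further systems of disjoint paths join the rest of $S$ to their starting points. The union of these paths and $L$ proves the claim.

**Minimum splits.** Take a split $(B,C)$ of $A$ that minimises $\mu(B)+\mu(C)$, and a robust set $R\subseteq A$. By symmetry assume $\mu(R\cap B)\ge\mu(R)$. The two inequalities for $\mu$ show that $(B\cup R,\,C\setminus R)$ is again a minimum split. So if $A$ is a disjoint union of robust *atoms*, some minimum split divides no atom.

Say that $B$ is *linked into* $A$ if $\mu(Y)\ge\mu(B)$ whenever $B\subseteq Y\subseteq A$. Both sides of a minimum split are linked into $A$. Indeed, if $\mu(Y)<\mu(B)$, then $(Y,\,C\setminus Y)$ is a better split. By submodularity, being linked is transitive. By Menger's theorem, if $B$ is linked into $A$, then $\mathcal P$ has $\mu(B)$ disjoint paths from $\partial B$ to $\partial A$.

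**The decomposition.** Given a robust union of atoms, build a binary tree on the atoms from the top down. From a robust set $A$ with several atoms, separate one atom $R$. Divide a non-robust set by a minimum split.

Every set that arises is robust or is linked into some set $A\setminus R$ as above. Moreover, $\partial(A\setminus R)\subseteq\partial A\cup\partial R$. By the claim, each boundary has size $O(k)$ and lies in a connected subgraph of bounded degree. The same then holds for each $S_t$, in $\mathcal P$ and therefore in $\mathcal I$.

Now process the initial decomposition from the bottom up. For each node $E_0$, maintain a partition of $E_0$ into at most $2^{\mu(E_0)}$ robust atoms whose trees are already built. Single edges are robust.

At an inner node, divide $E_0$ by minimum splits that respect the atoms of its children, until all sets are robust. Each split decreases $\mu$, so at most $2^{\mu(E_0)}$ sets result. Build their trees as above. The root is robust, since its boundary is empty.

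Each step involves only $2^{O(k)}$ atoms and their boundaries. To find a minimum split of $A$, guess for each element of $\partial A$ whether it occurs on one side, the other or both, and compute a minimum vertex cut. The total time is $2^{O(k)}n$.

**The trees.** In a bounded-degree connected subgraph of $\mathcal I$ containing $S_t$, replace each angle by its vertex. This creates no soft link. So some tree without angles contains the vertices and tags of $S_t$ and has at most a constant number $\Delta$ of soft links at each node.

Let $T_t$ be such a tree with the fewest soft links, and subject to this with the fewest links. Its leaves lie in $S_t$. If it met a wall component in a disconnected set, we could add a path in that component and delete a soft link from the resulting cycle. This would contradict minimality.

The sets $S_t$, together with one bag per edge, form a tree decomposition of $\mathcal I$. We run the Steiner tree dynamic programme of [3] on both sides of every edge of this decomposition, in two passes. A state records the used elements of the bag, their numbers of soft links, and their partition into components. By (K5), $2^{O(k)}$ partial solutions per table suffice.

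Only forests whose leaves lie in the bag can extend to an optimum, so each partial solution can be stored in size $O(k)$. Combining the three tables at $t$ yields $T_t$. ∎

*Proof of Lemma 3.5.* Let $\mathcal W$ be the wall subdrawing of the given drawing. Consider all drawings with the same abstract planarisation and a wall subdrawing equivalent to $\mathcal W$. They are all tame. By Lemma 2.1, a rearrangement stays in this family if it preserves the orders of the walls and a consistent labelling by the faces of $\mathcal W$.

Choose a member that minimises the sum, over all corners, of the distance in the decomposition between the two edges of the corner.

Fix a node $A$, and use the two colours $A$ and its complement. It suffices to bound this trace. A *move* is a rearrangement within the family that keeps all unmixed corners and reduces the number of mixed ones. By the triangle inequality through the tree edge above $A$, a move would decrease the sum. So no move exists.

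Call an angle or wall face *mixed* if it borders walls of both colours. By (T2), (T3) and Lemma 2.2(c), there are $O(k)$ mixed angles and faces. There are also $O(k)$ terminals.

**Monogons.** A *monogon* is a disc region with only one corner at a terminal. We show that there are $O(k)$ of them. We may ignore those at crossings and at terminals of trace degree two.

Let $X$ be a monogon at a vertex $v$. Its boundary lies in one wall face $f$. If $X$ has no walls, transferring it to any other mixed corner at $v$ is a move. So $X$ has walls.

Let $\alpha$ be the angle containing the trace edge just before $X$; if $v$ has no walls, let $\alpha$ be the whole neighbourhood of $v$. Transferring $X$ to another mixed corner in $\alpha$ would be a move, so there is none. Two cases remain.

- If $X$ has a wall at $v$, then $\alpha$ is mixed.
- Otherwise the walls bounding $\alpha$ have the other colour, so $f$ is mixed. A second such monogon for the same pair $(v,f)$ would allow a move. By planarity there are $O(k)$ such pairs.

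**Reduction to lenses.** Give each corner of the trace at a centre the weight $1-1/d-1/j$. Here $d\ge2$ is the degree of the centre, and $2j$ is the length of the boundary walk containing the corner. By Euler's formula, the total weight is at most the number of terminals.

The weight is at least $-1/2$ if $j=1$, zero if $d=j=2$, and at least $1/6$ otherwise. There are $O(k)$ monogons and $O(k)$ boundary walks of non-disc regions. So all but $O(k)$ of these corners belong to *lenses*. A lens is a disc region bounded by a walk $u,z,v,z'$, where $z,z'$ are centres of degree two and the *tips* $u,v$ are vertices, possibly equal.

Lenses that share a side form $O(k)$ chains, along which the colours alternate.

**Lenses.** In a chain of length at least three, exchanging adjacent lenses $X,Y$ reduces the number of mixed corners. It is a move if one of them has no walls. It is also a move if all three of their sides lie in one wall face and at neither tip both have walls. So in each adjacent pair both lenses have walls, and one of the following holds.

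1. Both have walls at some tip. The angle between these walls is mixed and determines the pair. There are $O(k)$ such pairs.
2. One of them is a *barrier*, that is, it contains a path of walls between its tips. Their common side lies in a mixed face.

The sides between two consecutive barriers of a chain lie in one wall face, which is enclosed between these barriers. So each mixed face accounts for at most two pairs of the second kind between barriers. Each chain has at most two further such pairs.

Thus there are $O(k)$ lenses, and the trace has $O(k)$ edges. ∎
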